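\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\def\p{\partial}
\def\ve{\varepsilon}
\def\f{\frac}
\def\na{\nabla}
\def\al{\alpha}
\def\la{\lambda}
\def\ka{\kappa}
\def\si{\sigma}
\def\dl{\delta}
\def\vp{\varphi}
\def\om{\omega}
\def\La{\Lambda}
\def\N{\mathcal N}
\def\cH{\mathcal H}
\def\cE{\mathcal E}
\def\X{\mathbb X}
\def\Y{\mathbb Y}
\def\fa{\mathfrak a}
\def\tn{\widetilde\nabla}
\def\sph{\mathbb S^2}
\def\dv{\operatorname{div}}
\newcommand{\sect}[1]{\vskip 0.6cm\centerline{\bf #1}\vskip 0.4cm}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{On the global stability of expanding bubbles\\ in a three-dimensional ideal liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}\vskip 0.3cm

We study a bubble that grows without bound in an incompressible, inviscid and irrotational liquid filling the rest of $\mathbb R^3$. The spherical motions obey the Rayleigh--Plesset equation, and their linear stability was examined by Plesset and Mitchell in the 1950s. We prove that every expanding spherical motion is globally nonlinearly stable, with no symmetry assumption on the perturbation. With surface tension, the perturbation need only be small in a Sobolev space. The linearized operator then behaves like $\p_t^2+\f{3}{1+t}\p_t+\f{1}{(1+t)^3}(-\Delta)^{3/2}$ on $\sph$, and the deviation of the surface from the sphere converges to a limit profile. Sobolev stability also holds for the decelerating $t^{2/5}$ cavity without surface tension, whose perturbations converge to spheres. In all remaining cases the Taylor sign condition fails, either for the spherical motion or for arbitrarily small perturbations of it. There we prove stability in the analytic class.

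\sect{\S 1. Introduction and main results}

The subject of this paper is the global existence and stability of a three-dimensional bubble which expands in an ideal liquid. At time $t$ the bubble has volume $V(t)$ and surface $S_t=\{r(t,\om)\om:\om\in\sph\}$. The liquid has density one and fills the exterior $\Omega_t$ of $S_t$. Its velocity is $u=\na_x\Phi$ and its pressure is $p=p_\infty-\p_t\Phi-\f12|u|^2$. The bubble contains vapor and a polytropic gas at the uniform pressure $p_v+GV^{-\gamma}$, where $G\ge0$ and $\gamma>1$.

Put $P=p_v-p_\infty$ and let $\si\ge0$ be the surface tension. Let $\nu$ be the unit normal pointing into the liquid, and let $\cH=\dv_S\nu$ be the sum of the principal curvatures. The free boundary Euler equations are
$$
\left\{
\begin{aligned}
&\Delta_x\Phi=0\ \text{ in }\Omega_t,\qquad \Phi\to0\ \text{ as }|x|\to\infty,\\
&S_t\text{ moves with normal velocity }\p_\nu\Phi,\\
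&\p_t\Phi+\tfrac12|\na_x\Phi|^2=\si\cH-P-GV^{-\gamma}\ \text{ on }S_t.
\end{aligned}\right.\eqno{(1.1)}
$$
By the transport theorem and Green's formula, the energy
$$
\mathsf e=\f12\int_{\Omega_t}|u|^2dx+\si|S_t|-PV+\f{G}{\gamma-1}V^{1-\gamma}\eqno{(1.2)}
$$
has derivative zero at every instant at which (1.1) holds.

Denote by $q(t,\om)=\om\cdot u(t,r(t,\om)\om)$ the radial velocity on $S_t$. For a nearly spherical surface, $r$ and $q$ can be prescribed freely and they determine $\Phi$ (see Lemma 2.3). We therefore impose
$$r(0,\om)=r_0(\om),\qquad q(0,\om)=q_0(\om).\eqno{(1.3)}$$

The spherical solutions are $r=R(t)$, $\Phi=-R^2\dot R/|x|$, where $R$ solves the Rayleigh--Plesset equation
$$R\ddot R+\f32\dot R^2=P+G\Big(\f{4\pi}3R^3\Big)^{-\gamma}-\f{2\si}{R}.\eqno{(1.4)}$$
We call a positive solution on $[0,\infty)$ {\it expanding} if $R(t)\to\infty$. Plesset \cite{Pl} found that a small deviation $a_n(t)Y_n(\om)$, where $Y_n$ is a spherical harmonic of degree $n\ge1$, satisfies to first order
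$$\ddot a_n+3\f{\dot R}{R}\dot a_n+(n-1)\Big((n+1)(n+2)\f{\si}{R^3}-\f{\ddot R}{R}\Big)a_n=0.\eqno{(1.5)}$$
This equation predicts that an expanding bubble keeps its spherical shape. We ask whether the same is true for the nonlinear problem (1.1).

Below, $\na$ and $\Delta$ refer to the round sphere, and $\langle\vp\rangle$ is the mean of $\vp$. The operator $\La$ multiplies spherical harmonics of degree $n$ by $n+1$, and $\|\vp\|_k=\|\La^k\vp\|_{L^2}$ is the norm of $H^k=H^k(\sph)$. Let $Z_1,Z_2,Z_3$ be the components of $x\wedge\na_x$. To measure analyticity we use
$$\|\vp\|_{k,\rho}=\sum_{I}\f{\rho^{|I|}}{|I|!}\|Z^I\vp\|_k,$$
where $I$ runs over all finite words in $\{1,2,3\}$. This norm is finite for some $\rho>0$ exactly when $\vp$ is real analytic.

Fix $m\in\{\f{17}2,\f{23}2,\f{29}2,\dots\}$. Put $\ell=\f32$ if $\si>0$ and $\ell=\f12$ if $\si=0$, and set
$$\ve=\|r_0-R(0)\|_{m+\ell}+\|q_0-\dot R(0)\|_m.$$
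By a solution we mean one for which $(r,q)$ is locally bounded in $H^{m+\ell}\times H^m$ and of class $C^1$ with values in $H^{m+\ell-2}\times H^{m-2}$. Such a solution is classical. Our main results are the following.

\head{Theorem 1.1.} {\it Let $\si>0$ and let $R$ be any expanding solution of (1.4). There are $\ve_0,C>0$ such that for $\ve\le\ve_0$ the problem (1.1), (1.3) has exactly one global solution with
$$\|r(t)-R(t)\|_{m+3/2}+(1+t)\|q(t)-\dot R(t)\|_m\le C\ve\qquad(t\ge0).\eqno{(1.6)}$$
There is a profile $a_\infty\in H^{m+3/2}$ such that
$$\|r(t)-R(t)-a_\infty\|_{m-3/2}\le C\ve(1+t)^{-1}.\eqno{(1.7)}$$
For every nonzero spherical harmonic $Y$ there are arbitrarily small analytic perturbations with $\int_{\sph}a_\infty Y\ne0$.}

\head{Theorem 1.2.} {\it Let $\si=P=0$, and let $R$ solve (1.4) with $\dot R(0)>0>\ddot R(0)$. There are $\ve_0,C>0$ such that the following holds for $\ve\le\ve_0$. Let $R_*$ be the solution of (1.4) with $R_*(0)=R(0)$ and $\dot R_*(0)>0$ which has the same energy as the data. Then (1.1), (1.3) has exactly one global solution with
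$$\|r(t)/R_*(t)-1\|_{m+1/2}+\|q(t)/\dot R_*(t)-1\|_m\le C\ve(1+t)^{-3/10}.\eqno{(1.8)}$$
The surface converges to a sphere: for some $x_*\in\mathbb R^3$ with $|x_*|\le C\ve$,
$$\|r(t)-R_*(t)-x_*\cdot\om\|_{m-1/2}\le C\ve(1+t)^{-1/10}.\eqno{(1.9)}$$}

\head{Theorem 1.3.} {\it Let $\si=0$, let $R$ be any expanding solution of (1.4), and let $\rho>0$. In this theorem put $\ve=\|r_0-R(0)\|_{m+1/2,\rho}+\|q_0-\dot R(0)\|_{m,\rho}$. There are $\ve_0,C>0$ such that the following holds for $\ve\le\ve_0$.

(i) If $P>0$, then (1.1), (1.3) has exactly one global solution with
$$\|r(t)-R(t)\|_{m+1/2,\rho/2}+(1+t)\|q(t)-\dot R(t)\|_{m,\rho/2}\le C\ve.\eqno{(1.10)}$$
The estimate (1.7) holds with an analytic $a_\infty$, and so does the last assertion of Theorem 1.1. Unless $a_\infty$ is a sum of spherical harmonics of degree at most one, there are arbitrarily large times $t$ at which $\p_\nu p<0$ somewhere on $S_t$.

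(ii) If $P=0$, fix in advance a time $t_1$ with $\dot R(t_1)>0>\ddot R(t_1)$. There is exactly one solution on $[0,t_1]$ satisfying (1.10), and Theorem 1.2 continues it for all $t\ge t_1$.}

\head{Remark 1.1.} {\it By Lemma 2.1 these theorems cover every expanding solution. Either $P>0$ and $\dot R\to\sqrt{2P/3}$, or $P=\si=0$ and $R$ grows like $t^{2/5}$. The first case is the growth of a cavitation bubble. It occurs, for example, whenever $\dot R(0)\ge0$ and $PR(0)>2\si$. The second is Lamb's model \cite{La} of an underwater explosion. In Theorem 1.1 the rescaled surface $S_t/R(t)$ tends to the unit sphere at the rate $t^{-1}$. The last assertion of that theorem shows that this rate is optimal, even if the center and radius are adjusted.}

\head{Remark 1.2.} {\it The closest earlier results are linear. Plesset and Mitchell \cite{PM} and Birkhoff \cite{Bi} studied (1.5) for growing and collapsing cavities; see also the survey \cite{PP}. Shapiro and Weinstein \cite{SW} proved decay for the linearization about an equilibrium bubble in a compressible liquid. Biro and Vel\'azquez \cite{BV} and Lai and Weinstein \cite{LW} proved nonlinear stability of equilibrium bubbles with heat conduction, under spherically symmetric perturbations. Collapsing cavities have recently been studied by Luo and Yang \cite{LY}. We know of no earlier global nonlinear stability result for (1.1) outside spherical symmetry.}

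\head{Remark 1.3.} {\it The local theory of the free boundary Euler equations is well developed; see \cite{BG,CS,SZ1,SZ2}. The global results for water waves, such as \cite{Wu,GMS,DIPP}, depend on dispersion along an unbounded surface. On a compact surface waves cannot escape, and normal form methods give long but finite lifespans \cite{BD}. Here expansion takes the place of dispersion. It plays the same role for the gas clouds of Sideris \cite{Si} and Had\v zi\'c and Jang \cite{HJ}, and for the elastic bodies of Jang and Leslie \cite{JL}.}

\head{Remark 1.4.} {\it When $\si=0$, the Sobolev theory requires the Taylor sign condition $\p_\nu p>0$ on $S_t$; see Ebin \cite{Eb}. For a spherical solution it reads $\ddot R<0$. For $P=0$, Theorem 1.2 covers exactly the expanding solutions which satisfy it at all times. For $P>0$ there are also solutions with $\ddot R<0$ at all times, but Theorem 1.3(i) shows that arbitrarily small perturbations of them lose the sign. This is a quadratic effect, invisible in (1.5), and it is our reason for working with analytic data in that case.}

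\head{Remark 1.5.} {\it We do not treat vorticity or viscosity in the liquid, and we have not tried to minimize $m$.}

\medskip
We now describe the proof. Its main idea comes from the work of Xu and Yin \cite{XY} on supersonic flow in a divergent nozzle. There the expansion makes the linearized operator degenerate at infinity and adds a damping term of size $1/t$. A multiplier with a carefully chosen power weight then gives global existence without any null condition. Equation (1.5) has the same structure. For $\si>0$, the multiplier $R^\theta\p_t$ produces the energy $R^\theta\dot a_n^2+\si n^3R^{\theta-3}a_n^2$. The signs are favorable if $\theta\le3$, and quadratic terms of size $R^{-3}a^2$ are integrable if $\theta>2$. We take $\theta=3$, which keeps the deviation bounded.

Three difficulties arise in the nonlinear problem. First, the capillary force becomes weak as $R\to\infty$, and the quadratic terms do not carry the same small factor. We must isolate the exact linear operator and leave a remainder which loses no derivative. We do this with the second order equation for the mean curvature and energies adapted to the moving surface, following \cite{BG,SZ1}. The modification of the curvature by a lower order term is taken from \cite{SZ2}. Second, when $\si=0$ the trace of $\Phi$ is not regular enough to serve as an unknown. As in \cite{ABZ} we use a trace of the velocity, here that of the harmonic function $x\cdot u$. Third, when $P=0$ one radial mode does not decay. We remove it by conservation of energy.

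The paper is arranged as follows. Section 2 collects facts on the spherical solutions and on the Dirichlet--Neumann operator. In \S3 we turn (1.1) into a system for the curvature. In \S4 we prove weighted estimates for the associated linear problem, and in \S5 we derive uniform nonlinear estimates. The theorems are proved in \S6.

\sect{\S 2. Spherical solutions and some preliminaries}

We write $A\asymp B$ if $C^{-1}B\le A\le CB$.

\head{Lemma 2.1.} {\it Let $R$ be expanding. Then one of the following holds.

(a) $P>0$, $\dot R\to\sqrt{2P/3}$, $R\asymp1+t$ and $|\ddot R|\le CR^{-2}$.

(b) $P=\si=0$, $R\asymp(1+t)^{2/5}$, and $\dot R>0>\ddot R$ for large $t$.

\noindent If $P=\si=0$ and $\dot R(0)>0>\ddot R(0)$, then $R$ is expanding and $\dot R\asymp R^{-3/2}$. In this case $g=GV^{-\gamma}/\dot R^2$ is nonincreasing, $g(0)<\f32$ and $g\le CR^{-3(\gamma-1)}$. The constants are locally uniform in $\dot R(0)$.}

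\head{Proof.} For a spherical solution, (1.2) and (1.4) give
$$\dot R^2=\f{2P}3-\f{2\si}{R}+\f1{2\pi R^3}\Big(\mathsf e-\f{GV^{1-\gamma}}{\gamma-1}\Big),\qquad
R\ddot R=\f\si R-\f{3\mathsf e}{4\pi R^3}+O(R^{-3\gamma}).\eqno{(2.1)}$$
Since $R\to\infty$, the first identity forces either $P>0$, or $P=\si=0<\mathsf e$. In both cases $\dot R\ne0$, hence $\dot R>0$, for large $t$. Now (a) and (b) follow from (2.1) by integration.

If $P=\si=0$, then $\f d{dt}(R^3\dot R^2)=2GR^2V^{-\gamma}\dot R$. So when $\dot R(0)>0$, the quantity $R^3\dot R^2$ is nondecreasing and bounded by $\mathsf e/2\pi$. The function $g$ is a constant multiple of $R^{-3(\gamma-1)}/(R^3\dot R^2)$, and $R\ddot R=(g-\f32)\dot R^2$. This proves the remaining assertions.\eop

Let $X:\sph\to\mathbb R^3$ be close to the identity map $\om$, and put $S=X(\sph)$. We regard functions on $S$ as functions on $\sph$. Let $\vp^e$ be the harmonic extension of $\vp$ to the exterior of $S$ which vanishes at infinity. Define
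$$\N\vp=-\p_\nu\vp^e,\qquad \tn\vp=\na_x\vp^e|_S=\na_S\vp-\nu\N\vp,\qquad
\Gamma(\vp,\psi)=\vp\N\psi+\psi\N\vp-\N(\vp\psi).$$
The operator $\N$ is symmetric on $L^2(S)$, and $\N=\La$ when $X=\om$. From the definitions,
$$\tn(\vp\psi)=\vp\tn\psi+\psi\tn\vp+\nu\Gamma(\vp,\psi),\qquad \tn\cdot\tn\vp=0.\eqno{(2.2)}$$

A map between Banach spaces is called {\it analytic} if, on a ball about the base point, it is the sum of a power series whose $j$-linear term has norm at most $C^{j+1}$. If the map also depends on time, $C$ is required to be independent of time. Only finitely many Sobolev indices will occur, so one smallness condition serves for all of them.

\head{Lemma 2.2.} {\it Let $l>3$. The following depend analytically on $X$ near $\om$ in $H^l$:

(i) the normal $\nu\in H^{l-1}$, the curvatures $\cH,|II|^2\in H^{l-2}$, and the operators $\na_S:H^k\to H^{k-1}$ and $\Delta_S:H^k\to H^{k-2}$ for $1\le k\le l$;

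(ii) $\N:H^k\to H^{k-1}$ for $\f12\le k\le l$;

(iii) $\Gamma:H^k\times H^k\to H^k$ for $2<k\le l-1$.}

\head{Proof.} Part (i) holds because $H^{l-1}$ and $H^{l-2}$ are algebras, and $H^{l-1}$ acts by multiplication on $H^k$ for $|k|\le l-1$.

For (ii) we flatten the boundary, as in \cite{NR}. Let $\Sigma=\{1<|y|<3\}$. A bounded linear extension of $X-\om$ gives a diffeomorphism $\Theta$ from $\{|y|>1\}$ to the exterior of $S$, such that $\Theta(y)-y$ is small in $H^{l+1/2}(\Sigma)$ and vanishes for $|y|\ge2$. Then $F_\vp=\vp^e\circ\Theta$ solves
$$\dv_y\big((I+M)\na_yF_\vp\big)=0,\qquad I+M=\det(\na_y\Theta)(\na_y\Theta)^{-1}(\na_y\Theta)^{-T}.$$
Here $M\in H^{l-1/2}(\Sigma)$ is analytic in $X$. It vanishes for $|y|\ge2$, and it vanishes identically for $X=\om$.

Let $k=\f12$ or $k=l$. If $J$ vanishes for $|y|\ge2$, the decaying solution of $\Delta_yF=-\dv_yJ$ with $F|_{|y|=1}=\vp$ satisfies
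$$\|F\|_{H^{k+1/2}(\Sigma)}\le C\big(\|\vp\|_k+\|J\|_{H^{k-1/2}(\Sigma)}\big).$$
Taking $J=M\na_yF$, we obtain $F_\vp\in H^{k+1/2}(\Sigma)$ as a Neumann series. The product of $\N\vp$ and the area density of $X$ is the trace of $-\om\cdot(I+M)\na_yF_\vp$. This trace lies in $H^{k-1}$. For $k=l$ this is the trace theorem, and for $k=\f12$ it is the normal trace of a divergence free $L^2$ field. Interpolation of each term of the power series gives the intermediate values of $k$.

For (iii), put $\Psi=F_{\vp\psi}-F_\vp F_\psi$. It vanishes for $|y|=1$, and $\Gamma(\vp,\psi)=\p_\nu(\Psi\circ\Theta^{-1})$. Let $\zeta$ be a cutoff equal to $1$ for $|y|\le\f73$ and to $0$ for $|y|\ge\f83$. Then
$$\dv_y\big((I+M)\na_y(\zeta\Psi)\big)=-2\zeta(I+M)\na_yF_\vp\cdot\na_yF_\psi+[\Delta_y,\zeta]\Psi.$$
The right side is analytic with values in $H^{k-1/2}(\Sigma)$. Indeed this space is an algebra, and the last term is supported where $F_\vp,F_\psi,F_{\vp\psi}$ are harmonic. Since $k\le l-1$, the operator on the left is a small perturbation of the isomorphism $\Delta_y:H^{k+3/2}\cap H^1_0(\Sigma)\to H^{k-1/2}(\Sigma)$. Hence $\zeta\Psi\in H^{k+3/2}(\Sigma)$, and $\Gamma(\vp,\psi)\in H^k$, analytically in $X$.\eop

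A prime will denote the differential with respect to $X$. Suppose that $X$ depends on a parameter $s$, and let $D=\p_s+\xi\cdot\na$ with $\xi$ tangent to $\sph$. The objects above commute with reparametrizations of $\sph$. Differentiating this invariance along the flow of $\xi$ gives
$$D\cH=\cH'(X)[DX],\qquad [D,\N]=\N'(X)[DX],\qquad [D,\Delta_S]=\Delta_S'(X)[DX].\eqno{(2.3)}$$
In the same way $D(\cH'(X)[\Xi])=\cH'(X)[D\Xi]+\cH''(X)[DX,\Xi]$. We also use the classical formulas
$$\cH'(X)[\Xi]=-(\Delta_S+|II|^2)(\Xi\cdot\nu)+\Xi\cdot\na_S\cH,\eqno{(2.4)}$$
$$\f d{ds}\int_S\vp\,dS=\int_S\big(D\vp+\vp\dv_SDX\big)dS.\eqno{(2.5)}$$
These identities extend by density to the Sobolev classes in which we apply them.

\head{Lemma 2.3.} {\it Let $k>3$ and let $X$ be near $\om$ in $H^k$. The operator $\mathcal B=X\cdot\tn:H^j\to H^{j-1}$ is invertible for $1\le j\le k$. For $B\in H^k$, the field $v=\tn\mathcal B^{-1}B$ belongs to $H^k$ and depends analytically on $(X,B)$.}

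\head{Proof.} For $X=\om$ we have $\mathcal B=-\La$, so invertibility follows from Lemma 2.2. Put $\mathcal Z=X\wedge\tn$. The operators $x\cdot\na_x$ and $x\wedge\na_x$ commute and preserve decaying harmonic functions. Hence $\mathcal B\mathcal Z=\mathcal Z\mathcal B$, and $X\wedge v=\mathcal B^{-1}\mathcal ZB\in H^k$. It remains to note that $|X|^2v=BX-X\wedge(X\wedge v)$.\eop

\sect{\S 3. Reformulation of the problem (1.1) with (1.3)}

We first choose a unit of speed $c(t)$. For Theorems 1.1 and 1.3 we take $c=1$, and in Theorem 1.3(ii) we restrict $t$ to $[0,t_1]$. For Theorem 1.2, note that $\dot R_*(0)=\dot R(0)+O(\ve)$. By the uniformity in Lemma 2.1 we may rename $R_*$ as $R$, and we take $c=\dot R$. Define
$$s=\int_0^t\f cR\,dt,\quad \al=\f{\dot R}c,\quad \la=\f{R\dot c}{c^2},\quad \beta=\f{\si}{Rc^2},\quad
g=\f G{c^2}\Big(\f{4\pi}3R^3\Big)^{-\gamma},\quad \fa_0=-\f{R\ddot R}{c^2}.$$
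The last five quantities are bounded. Since $P/c^2=P$ for both choices of $c$, we have
$$R_s=\al R,\qquad \al_s=-\fa_0-\la\al,\qquad \fa_0=\tfrac32\al^2-P-g+2\beta.\eqno{(3.1)}$$
By Lemma 2.1, when $c=1$,
$$\la=0,\quad \beta+g+|g_s|+|\fa_0|\le CR^{-1},\quad \al\ge-CR^{-1/2},\quad \int R^{-1/2}ds<\infty.\eqno{(3.2)}$$
When $c=\dot R$,
$$\al=1,\quad R=R(0)e^s,\quad -\la=\fa_0=\tfrac32-g\ge\fa_0(0)>0,\quad \int_0^\infty(g+|g_s|)ds<\infty.\eqno{(3.3)}$$

From now on $S$ is the rescaled surface $S_t/R$. We set
$$X=e^\eta\om=\f rR\,\om,\qquad v=\f uc\Big|_{S_t},\qquad B=X\cdot v=\al+b,\qquad U=(\eta,b),$$
and we use the spaces
$$\X_k=H^{k+\ell}\times H^k,\qquad \Y_k=H^{k+\ell-2}\times H^{k-2}.$$
In this section $k\in\{m,m-2,m-3\}$, so that $k\ge\f{11}2$. By Lemma 2.3, $v\in H^k$ is an analytic function of $U\in\X_k$. Repeated indices are summed. Define
$$\xi=e^{-\eta}\big(v-(v\cdot\om)\om\big),\qquad D=\p_s+\xi\cdot\na,\qquad \varpi=P+g\langle e^{3\eta}\rangle^{-\gamma},$$
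$$\fa=\tfrac12\Gamma(v_i,v_i)-\varpi\N1,\qquad A=-\la v+\beta\tn\cH-\fa\nu.$$
By Lemma 2.2, $\fa$ is analytic with values in $H^k$ if $\si>0$, and in $H^{k-1/2}$ if $\si=0$. By (2.2),
$$\fa\nu=\tn\big(\varpi+\tfrac12|v|^2\big)-v_i\tn v_i.\eqno{(3.4)}$$

\head{Lemma 3.1.} {\it Let $U$ be a $C^1$ curve in $\X_{m-2}$, with $U(s_0)$ small in $\X_m$. The boundary conditions in (1.1) hold at the instant $s_0$ if and only if, at that instant,
$$D\eta=e^{-2\eta}B-\al,\qquad DB=|v|^2-\al B+X\cdot A.\eqno{(3.5)}$$
In that case we also have, at $s_0$,
$$DX=v-\al X,\qquad Dv=A.\eqno{(3.6)}$$}

\head{Proof.} By the choice of $\xi$, the vector $DX-(v-\al X)$ is radial. The kinematic condition says that it is tangent to $S$, hence that it vanishes. This is the first equation of (3.5). When it holds, $D$ is $R/c$ times the material derivative.

Let $\Upsilon$ be the difference of the two sides of the last equation in (1.1), divided by $c^2$. The material derivative of $u$ is $\na_x\p_t\Phi+u_i\na_xu_i$, and $\p_t\Phi$ and $u_i$ are decaying harmonic functions. Therefore (3.4) gives $Dv=A+\tn\Upsilon$. So the second equation of (3.5) says that $\mathcal B\Upsilon=0$, and by Lemma 2.3 this means $\Upsilon=0$.\eop

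Next we linearize (3.5) at $U=0$. We write $\doteq$ for equality up to terms of second order in $U$. Put $z=b-\al\eta$, so that $v\cdot\om\doteq\al+z$. We have
$$\cH\doteq2-(\Delta+2)\eta,\qquad \N1\doteq1+(\La-2)\eta,\qquad |v|^2\doteq\al^2+2\al z.$$
To first order the potential of $v$ is $-\al/|x|$ plus the harmonic extension from $\sph$ of
$$\chi=-\La^{-1}(z+2\al\eta).\eqno{(3.7)}$$
Differentiating the square of its gradient in the radial direction gives
$$v\cdot\N v\doteq2\al^2-10\al^2\eta-\al\La(\La+3)\chi\doteq2\al^2\N1+\al(\La+3)z.$$
Hence $\f12\Gamma(v_i,v_i)\doteq\f32\al^2\N1+3\al z$. Using (3.1) and the radial component of (3.6), we find that the linearization of (3.5) is
$$\eta_s+\al\eta=z,\qquad z_s+(3\al+\la)z+\mathcal P\eta=0,\eqno{(3.8)}$$
where
$$\mathcal P=\beta\La(-\Delta-2)+\fa_0(\La-2)+3\gamma g\langle\,\cdot\,\rangle.$$
For $a=R\eta$ and degrees $n\ge1$, this is Plesset's equation (1.5).

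We now introduce the unknowns in which the estimates will be made. Put
$$K(X)=\cH-2+\tfrac32(|X|^2-1),\qquad \ka=K(X),\qquad w=K'(X)[v-\al X]+\al\ka,\qquad W=(\ka,w).$$
The map $U\mapsto W$ is analytic from $\X_k$ to $\Y_k$, and
$$\ka\doteq(1-\Delta)\eta,\qquad w\doteq(1-\Delta)z.\eqno{(3.9)}$$
By the inverse function theorem it is an analytic diffeomorphism near $0$, uniformly in $s$. The inverses for the different values of $k$ agree. Thus functions of $U$ may be regarded as functions of $W$. The initial value $W_0$ satisfies $\|W_0\|_{\Y_m}\le C\ve$. Finally, set
$$(\mu,L)=(\beta,1-\Delta_S)\ \text{ if }\si>0,\qquad (\mu,L)=(1,\fa)\ \text{ if }\si=0,$$
$$\mathcal J=3\beta\La-\fa_0(\La-2)-3\gamma g\langle\,\cdot\,\rangle\ \text{ if }\si>0,\qquad
\mathcal J=2\fa_0-3\gamma g\langle\,\cdot\,\rangle\ \text{ if }\si=0.$$

\head{Lemma 3.2.} {\it For curves which are small in $\X_m$ and $C^1$ in $\X_{m-2}$, the system (3.5) is equivalent at each instant to
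$$
\left\{\begin{aligned}
&D\ka+\al\ka-w=0,\\
&Dw+(3\al+\la)w+\mu L\N\ka-\mathcal J\ka=Q(s,W).
\end{aligned}\right.\eqno{(3.10)}
$$
Here $Q$ is analytic from $\Y_k$ to $H^{k-2}$, and $\|Q(s,W)\|_{k-2}\le C\|W\|_{\Y_k}^2$.}

\head{Proof.} The value of $U_s$ prescribed by (3.5) lies in $\X_{m-3/2}$. Move $U$ with this velocity. Then (3.6) and (2.3) give the first equation of (3.10), and also
$$Dw=K'(X)\big[A-\al(v-\al X)-\al_sX\big]+K''(X)[v-\al X,v-\al X]+\al_s\ka+\al(w-\al\ka).\eqno{(3.11)}$$
Since $U\mapsto W$ is a diffeomorphism from $\X_{m-2}$ to $\Y_{m-2}$, these two equations are equivalent to (3.5). It remains to analyze (3.11).

We say that two expressions agree modulo $H^j$ if their difference is an analytic function of $U\in\X_k$ with values in $H^j$. The sign $\equiv$ means agreement modulo $H^{k-2}$. The map $K$ is analytic from $H^k$ to $H^{k-2}$, and $v,X\in H^k$. Hence
$$Dw\equiv K'(X)[\beta\tn\cH-\fa\nu].$$

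{\bf Case 1: $\si>0$.} Here $X\in H^{k+3/2}$, $\cH\in H^{k-1/2}$ and $\fa\nu\in H^k$. By (2.4),
$$Dw\equiv\beta\big((\Delta_S+|II|^2)\N\cH+|\na_S\cH|^2+3X\cdot\tn\cH\big)\equiv\beta\Delta_S\N\cH.$$
Since $\cH-\ka\in H^{k+3/2}$ and $\N\ka\in H^{k-3/2}$, we get $Dw\equiv-\beta(1-\Delta_S)\N\ka$.

{\bf Case 2: $\si=0$.} Here $X\in H^{k+1/2}$, $\fa,\nu\in H^{k-1/2}$ and $\cH\in H^{k-3/2}$. By (2.4), $Dw\equiv\Delta_S\fa$. We compute $\tn\cdot(\fa\nu)$ in two ways. By (3.4) and (2.2),
$$\tn\cdot(\fa\nu)=-\tn v_i\cdot\tn v_i-\nu\cdot\Gamma(v_i,\tn v_i),$$
which belongs to $H^{k-1}$ by Lemma 2.2(iii). By (2.2) alone,
$$\tn\cdot(\fa\nu)=-\N\fa+\fa(\cH-\nu\cdot\N\nu)+\nu\cdot\Gamma(\fa,\nu),$$
and $2\nu\cdot\N\nu=\Gamma(\nu_i,\nu_i)+\N1\in H^{k-1/2}$. Therefore $\N\fa=\fa\cH$ modulo $H^{k-1}$, and
$$\N^2\fa\equiv\N(\fa\cH)=\fa\N\cH+\cH\N\fa-\Gamma(\fa,\cH)\equiv\fa\N\ka.$$
Next put $\Xi=\tn\fa\in H^{k-3/2}$. The identity $\tn\cdot\Xi=0$ reads $\Delta_S\fa-\cH\N\fa=\nu\cdot\N\Xi$. Since $\nu\cdot\Xi=-\N\fa$, it follows that
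$$\Delta_S\fa+\N^2\fa=\cH\N\fa+\Gamma(\nu_i,\Xi_i)-\Xi\cdot\N\nu\equiv0.$$
Thus $Dw\equiv-\fa\N\ka$.

In both cases $Dw+\mu L\N\ka$ is an analytic function of $W\in\Y_k$ with values in $H^{k-2}$, and it vanishes at $W=0$. By (3.8) and (3.9), its differential there is $-(3\al+\la)w+\mathcal J\ka$. Taylor's formula gives the bound for $Q$.\eop

\head{Remark 3.1.} {\it Apart from $Q$, the system (3.10) is linear in $W$, with coefficients depending on $U$. By Lemma 2.2, this linear operator maps $\Y_{k+3/2}$ to $\Y_k$ and $\Y_k$ to $\Y_{k-3/2}$, analytically in $U\in\X_k$. Since $\xi=0$ at $U=0$, we may also write (3.10) as
$$\ka_s+\al\ka-w=f_1,\qquad w_s+(3\al+\la)w+\mathcal P\ka=f_2.\eqno{(3.12)}$$
Here $f=(f_1,f_2)$ is an analytic function of $W\in\Y_m$ which vanishes to second order at $0$. It takes values in $\Y_{m-3/2}$, and in $\Y_{m-1}$ if $\si=0$. The map $f$ commutes with rotations of $\sph$, and so do the changes of unknowns between $(r,q)$, $U$ and $W$.}

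\sect{\S 4. Weighted energy estimates for the linear problem}

In this section we are in the setting of Theorem 1.1 or Theorem 1.2. Let $U(s)$ be a given curve, small in $\X_m$ and $C^1$ in $\X_{m-2}$, and put
$$h(s)=\|U\|_{\X_m}+\|U_s\|_{\X_{m-2}}+|g_s|.$$
Let $k\in\{m,m-3\}$. Then $k-2=2\ell j+\f12$ for an integer $j\ge1$. Put $\mathcal D=(L\N)^j$ and
$$E_1(\vp,\psi)=\int_S\mathcal D\vp\;\N\mathcal D\psi\,dS,\qquad E_2(\vp,\psi)=\int_S\N\mathcal D\vp\;L\N\mathcal D\psi\,dS.$$
These are symmetric forms on $\mathbb E_1=H^{k-2}$ and $\mathbb E_2=H^{k+\ell-2}$ respectively.

\head{Lemma 4.1.} {\it For $i=1,2$ we have $E_i(\vp,\vp)\asymp\|\vp\|^2_{\mathbb E_i}$. If $\vp$ and $\psi$ have two more derivatives than the respective forms require, and $\vp$ is $C^1$ in $s$ with values in $\mathbb E_i$ in (4.2), then
\begin{align*}
&E_1(\vp,L\N\psi)=E_2(\vp,\psi)\qquad(\vp\in H^k,\ \psi\in H^{k+\ell}),\tag{4.1}\\
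&\Big|\f d{ds}E_i(\vp,\vp)-2E_i(\vp,D\vp)\Big|\le Ch\,E_i(\vp,\vp),\tag{4.2}\\
&E_i(\vp,\Delta\vp)\le CE_i(\vp,\vp).\tag{4.3}
\end{align*}}

\head{Proof.} Put $l=m+\ell-2$. In the two forms, $\N$ acts only on spaces with index in $[\f12,l]$, and $\Delta_S$ on spaces with index in $[1,l]$. When $\si=0$, the function $\fa$ multiplies only spaces with index in $[0,m-\f52]$. So by Lemma 2.2 the forms depend analytically on $U\in\X_{m-2}$. At $U=0$ they are given by positive functions of $\La$ of the right orders; when $\si=0$ we use $\fa_0\ge\fa_0(0)>0$. This proves the equivalence of norms. The identity (4.1) follows from the symmetry of $\N$ and from $\mathcal DL\N=L\N\mathcal D$.

We have $\|DX\|_l\le Ch$, and also $\|D\fa\|_{m-5/2}\le Ch$ when $\si=0$. By (2.3) and Lemma 2.2, the commutators $[D,\N]$ and $[D,L]$ act between the same spaces as $\N$ and $L$, with norms at most $Ch$. The factor $\dv_SDX$ in (2.5) has norm at most $Ch$ as a multiplier on $H^{1/2}$, $H^1$ and $L^2$. Now (4.2) follows from (2.5) and Leibniz' rule.

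The same argument, with $D$ replaced by a rotation field $Z$, gives
$$|E_i(Z\vp,\psi)+E_i(\vp,Z\psi)|\le C\|\vp\|_{\mathbb E_i}\|\psi\|_{\mathbb E_i}.$$
Taking $\psi=Z\vp$, we get $E_i(\vp,Z^2\vp)\le-E_i(Z\vp,Z\vp)+C\|\vp\|_{\mathbb E_i}\|Z\vp\|_{\mathbb E_i}\le C\|\vp\|_{\mathbb E_i}^2$. Since $\Delta=Z_1^2+Z_2^2+Z_3^2$, this proves (4.3).\eop

\head{Theorem 4.1.} {\it Let $0\le\dl\le1$, and let $(\ka,w)\in C(\Y_{k+2})\cap C^1(\Y_k)$ solve the linear system
$$
\left\{\begin{aligned}
&D\ka+\al\ka-w=\dl\Delta\ka+F_1,\\
&Dw+(3\al+\la)w+\mu L\N\ka-\mathcal J\ka=\dl\Delta w+F_2,
\end{aligned}\right.\eqno{(4.4)}
$$
whose coefficients are evaluated at $U$.

(i) If $\si>0$, then $\cE=R^3E_1(w,w)+\si R^2E_2(\ka,\ka)\asymp\|(R\ka,R^{3/2}w)\|_{\Y_k}^2$ satisfies
$$\cE_s\le C(R^{-1/2}+h+\dl)\cE+CR^{3/2}\|F\|_{\Y_k}\cE^{1/2}.\eqno{(4.5)}$$

(ii) If $\si=0$, then $\cE=E_1(w,w)+E_2(\ka,\ka)$ satisfies
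$$\cE_s\le\big(-\tfrac{15}8+Ch+C\dl\big)\cE+C\|\ka\|_0^2+C\|F\|_{\Y_k}\cE^{1/2}.\eqno{(4.6)}$$}

\head{Proof.} Write $E_1=E_1(w,w)$ and $E_2=E_2(\ka,\ka)$. By Lemma 4.1,
\begin{align*}
\p_sE_1&\le-2(3\al+\la)E_1-2\mu E_2(w,\ka)+2E_1(w,\mathcal J\ka+F_2)+C(h+\dl)E_1,\\
\p_sE_2&\le-2\al E_2+2E_2(\ka,w)+2E_2(\ka,F_1)+C(h+\dl)E_2.
\end{align*}

(i) Here $\la=0$, $R^3\mu=\si R^2$ and $R_s=\al R$. In $\cE_s$ the terms $E_2(w,\ka)$ cancel, and so do the terms $\al E_2$. We are left with
$$\cE_s+3\al R^3E_1\le2R^3E_1(w,\mathcal J\ka+F_2)+2\si R^2E_2(\ka,F_1)+C(h+\dl)\cE.$$
By (3.2), $\|\mathcal J\ka\|_{k-2}\le CR^{-1}\|\ka\|_{k-1}\le CR^{-2}\cE^{1/2}$. Also $\|w\|_{k-2}\le CR^{-3/2}\cE^{1/2}$ and $\al\ge-CR^{-1/2}$. This gives (4.5).

(ii) Here $\mu=\al=1$ and $3\al+\la\ge\f32$, so the damping terms contribute at most $-2\cE$. The operator $\mathcal J$ has order zero. By interpolation,
$$2E_1(w,\mathcal J\ka)\le C\|\ka\|_{k-2}\cE^{1/2}\le\tfrac18\cE+C\|\ka\|_0^2.$$
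This gives (4.6).\eop

The term $\|\ka\|_0^2$ in (4.6) is controlled by the next lemma.

\head{Lemma 4.2.} {\it Assume (3.3), and let $k$ be any real number. Let $W$ solve (3.12) on an interval starting at $0$, with a given right side $f$. Suppose that
$$\|W(0)\|_{\Y_k}\le N,\qquad \|f\|_{\Y_k}+|\langle w\rangle+\fa_0\langle\ka\rangle|\le Ne^{-3s/2}.$$
Then there is a spherical harmonic $Y$ of degree one, with $\|Y\|_0\le CN$, such that
$$\|\ka-e^{-s}Y\|_{k-3/2}\le CNe^{-5s/4}.$$
The constant $C$ does not depend on the interval.}

\head{Proof.} We treat separately the components of each degree $n$.

For $n=0$ the hypothesis gives $\ka_s+(\f52-g)\ka=O(Ne^{-3s/2})$. Hence $|\ka|\le CNe^{-3s/2}$.

For $n=1$ we have $w_s+(\f32+g)w=f_2$, so $|w|\le CN(1+s)e^{-3s/2}$. Then $(e^s\ka)_s=O(Ne^{-s/4})$. We take for $Y$ the limit of $e^s\ka$ at the right end of the interval.

For $n\ge2$ put $\tilde w=w+\ka/4$ and $\Omega_n=\fa_0(n-1)-\f1{16}-\f g4$. Then
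$$\ka_s+\tfrac54\ka=\tilde w+f_1,\qquad \tilde w_s+(\tfrac54+g)\tilde w+\Omega_n\ka=f_2+\tfrac14f_1.$$
Once $g\le\f12$, we have $\Omega_n\asymp n$ and $|\p_s\Omega_n|\le C|g_s|\Omega_n$. So $e_n=|\tilde w|^2+\Omega_n|\ka|^2$ satisfies
$$\p_se_n\le\big(-\tfrac52+C|g_s|\big)e_n+C\big(n^{1/2}|f_1|+|f_2|\big)e_n^{1/2}.$$
On the bounded interval where $g>\f12$ we use $|\tilde w|^2+n\fa_0|\ka|^2$ instead. It satisfies the same inequality with a constant $C$ in place of the first coefficient, because $\Omega_n-n\fa_0$ is bounded. Multiply by $(n+1)^{2(k-2)}$, sum over $n$, and apply Gronwall's inequality. As $\f32>\f54$, this gives the stated bound.\eop

\sect{\S 5. Uniform weighted estimates for the nonlinear problem}

For the Sobolev results we add $\dl\Delta\ka$ and $\dl\Delta w$ to the right sides of (3.10), and we take $W(0)=e^{\dl\Delta}W_0$. We call this the regularized problem.

By Remark 3.1 it is a semilinear parabolic system. Its nonlinearity is locally Lipschitz from the part of $\Y_{m+3/2}$ on which $\|W\|_{\Y_m}$ is small into $\Y_m$, and it is bounded there by $C\|W\|_{\Y_{m+3/2}}$. Since $\f32<2$, the theory in \cite[\S3.3]{He} gives a unique local solution. This solution is continuous in $\Y_{m+3/2}$, and it belongs to $C(\Y_{m+2})\cap C^1(\Y_m)$ for $s>0$. Because of the linear bound, it continues as long as $\|W\|_{\Y_m}$ stays small.

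The equation gives $\|W_s\|_{\Y_{m-2}}\le C\|W\|_{\Y_m}$. Hence the corresponding curve $U$ satisfies
$$h\le C\|W\|_{\Y_m}+|g_s|.\eqno{(5.1)}$$

\head{Theorem 5.1.} {\it In the setting of Theorem 1.1 or 1.2 there are $\ve_0,C>0$ with the following property. If $0<\ve\le\ve_0$, $s_1>0$ and $0<\dl\le\dl_0(\ve,s_1)$, then the regularized solution exists on $[0,s_1]$ and satisfies
$$\|(R\ka,R^{3/2}w)\|_{\Y_m}\le C\ve\quad\text{if }\si>0,\qquad \|W\|_{\Y_m}\le C\ve e^{-3s/4}\quad\text{if }\si=0.\eqno{(5.2)}$$}

\head{Proof.} We use Theorem 4.1 with $k=m$ and $F=(0,Q)$.

Let $\si>0$. As long as $\cE$ is small, $\|W\|_{\Y_m}\le CR^{-1}\cE^{1/2}$. Hence $h\le CR^{-1}$ by (5.1), and $\|Q\|_{m-2}\le CR^{-2}\cE$. Now (4.5) gives
$$\cE_s\le C(R^{-1/2}+\dl)\cE.$$
If $\dl s_1\le1$, then (3.2) yields $\cE\le C\ve^2$. A continuity argument proves (5.2).

Let $\si=0$. Suppose that $\|W\|_{\Y_m}\le M\ve e^{-3s/4}$ on $[0,s_2]\subset[0,s_1]$, where $M^2\ve\le1$. The constants below do not depend on $M$. Let $\mathcal C(s,W)$ be the energy (1.2) of the state $W$ minus the energy of the spherical solution, divided by $4\pi R^3\dot R^2$. With $\psi=\mathcal B^{-1}B$ we have
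$$\mathcal C=\f1{8\pi}\int_S\psi\N\psi\,dS-\f12+\f{g}{3(\gamma-1)}\big(\langle e^{3\eta}\rangle^{1-\gamma}-1\big).$$
This is an analytic, rotation invariant function of $W\in\Y_{m-2}$. So its differential at $0$ can be computed on spherical states, and we find
$$\mathcal C=\langle w\rangle+\fa_0\langle\ka\rangle+O\big(\|W\|_{\Y_{m-2}}^2\big).\eqno{(5.3)}$$
By the choice of $R_*$, $\mathcal C(0,W_0)=0$. By Lemmas 3.1 and 3.2, the derivative of $R^3\dot R^2\mathcal C$ along the unregularized vector field is zero. The regularization changes the initial value and the vector field by $O(\dl)$ in $\Y_{m-2}$. Therefore $|\mathcal C|\le C(1+s_1)\dl$ on $[0,s_2]$.

The solution satisfies (3.12) with $f+\dl\Delta W$ in place of $f$. If $\dl$ is small in terms of $\ve$ and $s_1$, then Remark 3.1 and (5.3) show that Lemma 4.2 applies with $k=m-2$ and $N=C\ve$. Hence $\|\ka\|_0\le C\ve e^{-s}$. For small $M\ve$ and $\dl$, the inequality (4.6) now gives
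$$\cE_s\le\big(-\tfrac74+C|g_s|\big)\cE+C\ve^2e^{-2s}.$$
Thus $\|W\|_{\Y_m}\le C_1\ve e^{-7s/8}$ with $C_1$ independent of $M$. We take $M=2C_1$ and conclude by continuity.\eop

For analytic data we use majorant series with a decreasing radius, in the form described in \cite{GN}. Let $\|W\|_{\Y_k,\rho}$ be defined like $\|\vp\|_{k,\rho}$, using the norm of $\Y_k$. If a bounded $j$-linear map $\mathcal M$ commutes with rotations, then the fields $Z_i$ act on it by Leibniz' rule. Hence
$$\|\mathcal M(\vp_1,\dots,\vp_j)\|_{\cdot,\rho}\le\|\mathcal M\|\prod_{i=1}^j\|\vp_i\|_{\cdot,\rho},\eqno{(5.4)}$$
and this holds coefficient by coefficient in $\rho$. By Remark 3.1, (5.4) applies to the power series of $f$ and of the changes of unknowns. In particular, $\|W_0\|_{\Y_m,\rho}\le C\ve$ in Theorem 1.3.

\head{Theorem 5.2.} {\it In the setting of Theorem 1.3, for small $\ve$, the system (3.12) has exactly one solution with $W(0)=W_0$ and
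$$\|(R\ka,R^{3/2}w)\|_{\Y_m,\rho/2}\le C\ve.\eqno{(5.5)}$$
It exists for all $s\ge0$ if $P>0$, and for $t\le t_1$ if $P=0$.}

\head{Proof.} Put $\hat W=(\hat\ka,\hat w)=(R\ka,R^{3/2}w)$. Then (3.12) becomes
$$\hat\ka_s=R^{-1/2}\hat w+Rf_1,\qquad \hat w_s+\tfrac32\al\hat w=-R^{1/2}\mathcal P\hat\ka+R^{3/2}f_2.\eqno{(5.6)}$$
Since $\si=0$, (3.2) shows that $R^{1/2}\mathcal P$ is a first order operator of size $O(R^{-1/2})$.

First replace $f$ and $W_0$ by their projections on spherical harmonics of degree at most $n$. This projection commutes with each $Z_i$ and increases none of our norms. For the resulting ordinary differential equation put $\phi(s,\varrho)=\|\hat W(s)\|_{\Y_m,\varrho}$. For every word $I$, (5.6) gives
$$\p_s\|Z^I\hat W\|_{\Y_m}\le CR^{-1/2}\|Z^I\hat W\|_{\Y_{m+1/2}}+CR^{3/2}\|Z^If\|_{\Y_m}.$$
We have $\|\vp\|_{k+1}\asymp\|\vp\|_k+\sum_i\|Z_i\vp\|_k$. By interpolation, for any $\theta>0$,
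$$C\|\hat W\|_{\Y_{m+1/2},\varrho}\le\theta\p_\varrho\phi+C_\theta\phi.$$
Moreover $\|W\|_{\Y_m,\varrho}\le CR^{-1}\phi$ coefficient by coefficient. So, as long as $\phi$ is small, (5.4) gives
$$\|f\|_{\Y_m,\varrho}\le C(1+\p_\varrho)\|f\|_{\Y_{m-1},\varrho}\le CR^{-2}\phi\,(\phi+\p_\varrho\phi).$$
Summing over $I$, we obtain
$$\p_s\phi\le R^{-1/2}\big((\theta+C\phi)\p_\varrho\phi+C_\theta\phi\big).\eqno{(5.7)}$$
Choose $\theta$ so that $2\theta\int R^{-1/2}ds\le\rho/8$, and put $\varrho(s)=\rho-2\theta\int_0^sR^{-1/2}$. While $C\phi\le\theta$, (5.7) gives $\f d{ds}\phi(s,\varrho(s))\le C_\theta R^{-1/2}\phi(s,\varrho(s))$. By continuity, $\phi(s,\varrho(s))\le C\ve$ for all $s$, uniformly in $n$. The approximations are thus bounded and locally equicontinuous in every Sobolev space. A subsequence converges to a solution, and (5.5) follows from Fatou's lemma.

Finally, consider two solutions satisfying (5.5). For each of them $\phi+\p_\varrho\phi\le C\ve$ when $\varrho\le\rho/4$. By (5.4), the majorant of their difference satisfies (5.7) for these radii, with $C\ve$ in place of the coefficient $C\phi$. Following the radius $\varrho(s)-\f34\rho$, we see that the difference is zero.\eop

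\sect{\S 6. Proofs of Theorems 1.1--1.3}

\head{Existence and uniqueness in Theorems 1.1 and 1.2.} Fix $s_1$. By Theorem 5.1, the regularized solutions are bounded in $\Y_m$ and uniformly Lipschitz in $\Y_{m-2}$ on $[0,s_1]$. As $\dl\to0$, a subsequence converges in $C([0,s_1];\Y_k)$ for every $k<m$. The limit $W$ satisfies (5.2). By Remark 3.1 with $k=m-2$, it solves (3.10). Its derivative $W_s$ is bounded in $\Y_{m-3/2}$ and continuous in $\Y_{m-7/2}$, hence continuous in $\Y_{m-2}$.

Suppose that two solutions have the same data and are small in $\Y_m$. Their difference $\bar W$ solves (4.4) with $\dl=0$ and with the coefficients of the first solution. The term $F$ consists of the difference of the values of $Q$, and of the differences of the coefficients applied to the second solution. By Lemma 3.2 and Remark 3.1 with $k=m-3$, we have $\|F\|_{\Y_{m-3}}\le C\|\bar W\|_{\Y_{m-3}}$. Theorem 4.1 and Gronwall's inequality give $\bar W=0$.

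Since $s_1$ is arbitrary, we obtain a unique global $W$. By Lemmas 3.1 and 3.2 it yields a solution of (1.1), (1.3). The bounds (1.6) and (1.8) follow from (5.2) and Lemma 2.1. In the same way, Theorem 5.2 and (5.4) give the existence and uniqueness statements of Theorem 1.3, the bound (1.10), and part (ii) of that theorem.

\head{Proof of (1.9).} By (3.9),
$$\|r-R-R(1-\Delta)^{-1}\ka\|_{m+\ell}\le CR\|W\|_{\Y_m}^2.\eqno{(6.1)}$$
In Theorem 1.2 the right side is $O(\ve^2R^{-1/2})$. The solution has $\mathcal C\equiv0$. So (5.2), (5.3) and Remark 3.1 allow us to apply Lemma 4.2 on $[0,\infty)$ with $k=m-1$ and $N=C\ve$. Define $x_*$ by $x_*\cdot\om=R(0)Y/3$. Since $R^{-1/4}\asymp(1+t)^{-1/10}$, we obtain (1.9).

\head{The limit profile for $P>0$.} In Theorems 1.1 and 1.3(i) we have $c=1$, $ds=dt/R$ and $\|W\|_{\Y_m}\le C\ve R^{-1}$. By (3.12) and (3.2),
$$\|(R^3w)_s\|_{m-7/2}=R^3\|f_2-\mathcal P\ka\|_{m-7/2}\le C\ve R.$$
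Integration gives
$$\|w\|_{m-7/2}\le C\ve R^{-2}.\eqno{(6.2)}$$
Hence $\|(R\ka)_s\|_{m-7/2}=R\|w+f_1\|_{m-7/2}\le C\ve R^{-1}$. So $R\ka$ converges in $H^{m-7/2}$ with error $O(\ve/(1+t))$. Together with (6.1) this proves (1.7). The regularity of $a_\infty$ follows from (1.6) or (1.10).

Now let $Y$ be a nonzero spherical harmonic. The system (5.6) holds for $\si\ge0$. Its component along $Y$ is a pair of scalar equations, in which $R^{1/2}\mathcal P$ is a function of size $O(R^{-1/2})$. Take $f=0$, and prescribe $(\hat\ka,\hat w)=(Y,0)$ at a large time $s_2$. The solution stays bounded by (3.2), and $\hat\ka$ changes by $O(\int_{s_2}^\infty R^{-1/2}ds)$ after $s_2$. So for large $s_2$ the limit of $\hat\ka$ is nonzero.

Extend this linear solution back to $s=0$, call it $W^0$, and solve the nonlinear problem with $W_0=\theta W^0(0)$ for small $\theta$. These data are analytic. The component of $\hat W-\theta\hat W^0$ along $Y$ has zero initial value and a source of size $O(\theta^2R^{-1/2})$. It is therefore $O(\theta^2)$ for all time. Hence $\int a_\infty Y\ne0$ for small $\theta\ne0$. This completes the proof of Theorem 1.1.

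\head{Loss of the Taylor sign condition in Theorem 1.3(i).} Integrate the identity
$$\dv_x\big((x\cdot u)u-\tfrac12|u|^2x\big)=-\tfrac12|u|^2$$
over $\Omega_t$. This gives
$$\f12\int_{\Omega_t}|u|^2dx=\f12\int_{S_t}|u|^2\,x\cdot\nu\,dS-\int_{S_t}(x\wedge u)\cdot(\nu\wedge u)\,dS.$$
By conservation of (1.2), the left side equals $PV+O(1)$. Also $3V=\int_{S_t}x\cdot\nu\,dS$. Therefore
$$\f12\int_{S_t}\Big(|u|^2-\f{2P}3\Big)x\cdot\nu\,dS=\int_{S_t}(x\wedge u)\cdot(\nu\wedge u)\,dS+O(1).\eqno{(6.3)}$$

With $\chi$ as in (3.7), we have $X\wedge v\doteq\om\wedge\na\chi$ and $\nu\wedge v\doteq\om\wedge\na(\chi+\al\eta)$. By (1.7), (6.2) and (3.9), we have $\eta=a_\infty/R+O(R^{-2})$ and $z=O(R^{-2})$ in $H^{m-3/2}$. Thus $\chi=-2\dot R\La^{-1}a_\infty/R+O(R^{-2})$. Let $a_{\infty,n}$ be the component of $a_\infty$ of degree $n$. The right side of (6.3) equals
$$R^3\int_{\sph}\na\chi\cdot\na(\chi+\al\eta)\,d\om+O(1)=-2R\dot R^2\sum_{n\ge2}\f{n(n-1)}{n+1}\|a_{\infty,n}\|_0^2+O(1).$$
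If some $a_{\infty,n}$ with $n\ge2$ is nonzero, this tends to $-\infty$. As $x\cdot\nu>0$, for every large $t$ there is then a particle on $S_t$ with $|u|^2<2P/3$.

On the other hand, $|u|^2\to2P/3$ uniformly on $S_t$. So the speed of this particle must increase at some later time. Since $\si=0$, the pressure is constant on $S_t$, and along the particle path
$$\f d{dt}\f{|u|^2}2=-(u\cdot\nu)\,\p_\nu p.$$
For large $t$ we have $u\cdot\nu>0$. Hence $\p_\nu p<0$ at that later time. This completes the proof of Theorem 1.3.\eop

\end{document}
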